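\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\title{Primitives of Betti numbers. Application to the fluctuations of strongly correlated Gaussian excursions.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\bf Abstract}

Let $f$ be a smooth stationary Gaussian field on $\R^d$, $d\ge2$. Let $N_R$ be the number of components, or any Betti number, of $\{f\ge u\}$ or $\{f=u\}$ in a cube $\La_R$ of side $R$, and let $\mu(u)=\lim R^{-d}\E N_R$. For covariances that decay regularly like $|x|^{-\beta}$, $0<\beta<2$, we prove that at every level
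\[
N_R-\E N_R=\sum_{1\le q<2/\beta}\frac{(-1)^q\mu^{(q)}(u)}{q!}\int_{\La_R}\wick{f(x)^q}\,dx+O_{L^2}(R^{d-1+\eps}).
\]
In the plane this determines the growth exponent of the variance at all levels. It also yields fields whose number of nodal components has a non-Gaussian limit. We obtain the first term, and the resulting central limit theorem, for regularly varying covariances of any index $\beta\in(0,d)$. For integrable covariances we show that the limiting variance is always positive.\\

{\bf Keywords:} Gaussian excursions, Betti numbers, nodal components, long-range dependence, non-central limit theorem

\section{Introduction}

The number of connected components of an excursion set, and its other Betti numbers, are used to describe random fields in cosmology, imaging and quantum chaos. Unlike the volume or the Euler characteristic, they are not integrals of a local density. The limit theory of Breuer, Dobrushin, Major and Taqqu \cite{BM,DM,T} therefore does not apply to them.

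Let $f$ be a smooth stationary Gaussian field with covariance $K$, and let $N_R$ be such a count at level $u$ in $\La_R=[-R/2,R/2]^d$. The law of large numbers for components is due to Nazarov and Sodin \cite{NS}. Central limit theorems are known for weakly dependent fields \cite{CLT,HL,McA}.

Much less is known when
\begin{equation}\label{rv}
K(x)\sim|x|^{-\beta}\mathcal L(|x|),\qquad 0<\beta<d,\quad \mathcal L\text{ slowly varying},
\end{equation}
as for the Cauchy covariance $(1+|x|^2)^{-\beta/2}$. Beliaev, McAuley and Muirhead bounded the variance of the component count by $CR^{2d-\beta}\mathcal L(R)$ \cite{Cov}, and obtained a matching lower bound for planar fields at suitable levels \cite{Fl}. In \cite[Section 1.2.1]{Cov} they leave open the asymptotics of the variance, the behaviour at possible anomalous levels where it is smaller, and the validity of a central limit theorem. The closest result that we know of is that of McAuley and Muirhead \cite{MM} for the lattice Gaussian free field. They obtain Gaussian and non-Gaussian limits at non-critical levels, from a chaos expansion controlled by percolation estimates.

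Theorem \ref{thm:long} shows that under \eqref{rv}, at every level,
\[
\Var N_R=\big(C_{d,\beta}\,\rho(u)^2+o(1)\big)R^{2d-\beta}\mathcal L(R),
\]
with a Gaussian limit if $\rho(u)\ne0$. Here $-\rho$ is a specific version of the derivative of the mean density $\mu$. Theorem \ref{thm:main} gives the expansion stated in the abstract. It shows that the first non-vanishing derivative of $\mu$ plays the role of the Hermite rank, and Example \ref{ex} shows that the central limit theorem can fail for the nodal count. No percolation estimate is used, and critical levels are included. Theorem \ref{thm:lower} is a lower bound of volume order. It answers the question, asked in \cite[Section 1.2.3]{Cov}, of whether the limiting variance is positive when $K$ is integrable.

The method starts from an idea of Lachi\`eze-Rey \cite{L}. He showed that the \emph{Euler primitive} $\int h(u)\chi(\{f\ge u\})du$ of a deterministic planar function is a Lebesgue integral with a bounded integrand. It is therefore continuous in $f$, although $\chi(\{f\ge u\})$ is not. His proof also averages over affine perturbations of $f$. We apply these two averages to Betti numbers. The primitive is then no longer local, but its \emph{derivative} in $f$ is still a Lebesgue integral with a bounded integrand, in which all the non-locality is carried by one bounded integer. A second average over the level, supplied by the low frequencies of the field, gives the smoothness of $\mu$. The intensities that appear are one-point analogues of the pivotal intensities of \cite{Cov}.

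Some questions remain. We do not prove that $\rho$ has finitely many zeros. At such a zero, we identify the limit law only when $\mu^{(q)}(u)\neq0$ for some $q<2/\beta$. This is the whole classical non-central range if $d=2$, but not if $d\ge3$. We also work with $C^\infty$ fields, whereas \cite{Cov} needs only three derivatives.

\section{Betti primitive}

In this section $d\ge1$, and all functions $\varphi,\psi,v$ are $C^\infty$ on $\R^d$. A box $B$ is a product of $d$ non-trivial compact intervals. It is partitioned into open faces $S$, its interior being one of them. We write $j=\dim S$, and $\nabla_S$, $D^2_S$ for the gradient and the Hessian along $S$. On a vertex, determinants equal $1$ and integration is evaluation.

A point $x\in S$ is a \emph{critical zero} of $\varphi$ if $\varphi(x)=0$ and $\nabla_S\varphi(x)=0$. It is non-degenerate if $\det D_S^2\varphi(x)\ne0$ and $\partial_i\varphi(x)\ne0$ for each coordinate direction normal to $S$. We call $\varphi$ \emph{regular} on $B$ if it has no critical zero there. We call $(\varphi,x)$ \emph{simple} if $x$ is the only critical zero and is non-degenerate.

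\begin{definition}
Let $X(\varphi)$ denote either $\{\varphi\ge0\}$ or $\{\varphi=0\}$. For regular $\varphi$, the \emph{count} $N(\varphi,B)$ is either the Betti number $b_k(X(\varphi)\cap B)$ over a fixed field, with $0\le k\le d-1$, or the number of components of $X(\varphi)$ contained in the interior of $B$. For other $\varphi$ it is $0$. One count is fixed throughout.
\end{definition}

Regular functions form a $C^1$-open set, on which $N(\cdot,B)$ is locally constant by Thom's isotopy lemma \cite{GM}. Suppose that $(\varphi,x)$ is simple and that $\psi$ is $C^2$-close to $\varphi$. Then $\psi|_S$ has a unique critical point $x_\psi$ near $x$, which is the only possible critical zero of $\psi$. If $\pm\psi(x_\psi)>0$, then $\psi$ can be joined through regular functions to $\psi\pm\eps$, and then to $\varphi\pm\eps$, for a small fixed $\eps$. Hence $N(\psi,B)$ takes a single value $N^\pm$ for each sign. The \emph{jump} is
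\[
J_B(\varphi,x)=N^+-N^-.
\]
It is locally constant among simple pairs. We set it to $0$ for the other pairs.

\begin{lemma}\label{lm:jump}
We have $|J_B|\le C_d$. Suppose that $x$ is the only point of $\R^d$ where $\varphi$ and $\nabla\varphi$ vanish, and that $\det D^2\varphi(x)\neq0$. Then $J_B(\varphi,x)$ takes the same value for all boxes in which $(\varphi,x)$ is simple and which contain a large enough ball around $x$.
\end{lemma}

Put $J_\infty(\varphi,x)=\limsup_{n\in\mathbb N}J_{x+\La_n}(\varphi,x)$. For $\theta=(a,b)\in\R^{1+d}$, let $A_\theta(x)=a+b\cdot x$. For $h\ge0$ bounded and measurable with compact support, the \emph{primitive} of the count is
\[
\mathcal N_\varphi(h)=\int_{\R^{1+d}}h(\theta)\,N(\varphi-A_\theta,B)\,d\theta .
\]
For $x\in S$ and $w$ in the normal space $S^\perp$, put $b=\nabla_S\varphi(x)+w$ and $\theta(x,\varphi,w)=(\varphi(x)-b\cdot x,b)$. These are exactly the parameters $\theta$ for which $x$ is a critical zero of $\varphi-A_\theta$. With $\theta=\theta(x,\varphi,w)$, define
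\[
\gamma(x,\varphi,h)=|\det D_S^2\varphi(x)|\int_{S^\perp}h(\theta)\,J_B(\varphi-A_\theta,x)\,dw .
\]

\begin{theorem}\label{thm:prim}
For all $\varphi$ and $v$, the primitive is finite and
\[
\mathcal N_{\varphi+v}(h)-\mathcal N_\varphi(h)=\int_0^1\sum_S\int_Sv(x)\,\gamma(x,\varphi+\tau v,h)\,dx\,d\tau .
\]
Replacing the factors $v(x)$ and $J_B$ by $|v(x)|$ and $C_d$ gives an upper bound for $\int h(\theta)|N(\varphi+v-A_\theta,B)-N(\varphi-A_\theta,B)|d\theta$.
\end{theorem}

No Morse assumption is needed. The lemma and the theorem are proved in Section \ref{pf:prim}. We now pass to random fields, under the following standing assumption.

\begin{assumption}\label{ass}
The field $f$ is centred, stationary and Gaussian, with $C^\infty$ paths. Its covariance $K$ tends to $0$ at infinity, and the support of its spectral measure has non-empty interior.
\end{assumption}

A compactly supported distribution whose Fourier transform vanishes on an open set is zero. Hence the jets of $f$ at distinct points are jointly non-degenerate, and $f$ has full support in $C^1(B)$. The field is mixing. The derivatives of $K$ are bounded, and so tend to $0$ by interpolation. We often use Bulinskaya's lemma \cite[Chapter 6]{AW}: a smooth random map from dimension $j$ to dimension $j+1$, whose values have locally bounded densities, a.s.\ has no zero.

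Let $g$ be an independent copy of $f$, let $0<t\le1$, and let $F=\psi+tg$ with $\psi$ deterministic. For $x\in S$, let $\phi_x$ be the density of $(F(x),\nabla_SF(x))$, and put
\[
p^B(x,\psi,t)=\phi_x(0)\,\E\big[J_B(F,x)\,|\det D_S^2F(x)|\ \big|\ F(x)=0,\ \nabla_SF(x)=0\big].
\]
Define $p^\infty$ in the same way, with $J_\infty$ and $S=\R^d$. Gaussian regression gives $|p^B|,|p^\infty|\le C\omega$, where
\[
\omega(x,\psi,t)=t^{-j-1}(1+|D^2\psi(x)|)^j\exp\Big(-c\,\frac{\psi(x)^2+|\nabla_S\psi(x)|^2}{t^2}\Big).
\]
The same bound holds if the jump is replaced by $C_d$.

By Bulinskaya's lemma, $(F,x)$ is a.s.\ simple in $B$ under the conditional law. The regression formula is continuous in $\psi$, so $p^B(x,\cdot,t)$ is continuous for the norm of $C^2(B)$. For interior $x$, Lemma \ref{lm:jump} applies a.s.\ along any given sequence of boxes, and dominated convergence gives
\begin{equation}\label{stab}
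p^B(x,\psi,t)\to p^\infty(x,\psi,t)\quad\text{as }\operatorname{dist}(x,B^c)\to\infty .
\end{equation}

\begin{corollary}\label{cor:gauss}
We have
\begin{align}
\E|N(F+v,B)-N(F,B)|&\le C\int_0^1\sum_S\int_S|v(x)|\,\omega(x,\psi+\tau v,t)\,dx\,d\tau,\label{lip}\\
\E N(F,B)&\le C\int_0^\infty\sum_S\int_S\omega(x,\psi-w,t)\,dx\,dw,\label{mean}\\
\E N(F+v,B)-\E N(F,B)&=\int_0^1\sum_S\int_Sv(x)\,p^B(x,\psi+\tau v,t)\,dx\,d\tau.\label{der}
\end{align}
\end{corollary}

\begin{proof}
The map $(F(x),\nabla_SF(x),w)\mapsto\theta$ has Jacobian $1$, so
\[
\E\gamma(x,F,h)=\int h(\theta)\,p^B(x,\psi-A_\theta,t)\,d\theta .
\]
Let $h$ run through an approximate identity at $0$. Since $F$ and $F+v$ are a.s.\ regular, Fatou's lemma and the bound in Theorem \ref{thm:prim} give \eqref{lip}. Taking $v$ constant and tending to $-\infty$ gives \eqref{mean}, again by Fatou's lemma. By \eqref{lip} with $v=-A_\theta$, we have $\E\mathcal N_F(h)\to\E N(F,B)$, and likewise for $F+v$. The identity in Theorem \ref{thm:prim} and the continuity of $p^B$ now give \eqref{der}.
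\end{proof}

\subsection{The mean density}

From now on $d\ge2$. Put $N_R=N(f-u,\La_R)$ and $\rho(u)=p^\infty(0,-u,1)$. Note that $|\rho(u)|\le Ce^{-cu^2}$.

\begin{proposition}
The limit $\mu(u)=\lim R^{-d}\E N_R$ exists, is positive, and equals $\int_u^\infty\rho$. For $R\ge1$ and $p<\infty$ we have $\|N_R\|_p\le C_pR^d$. If $\La_R$ is divided into cubes $Q$ of side $L\ge1$, then
\begin{equation}\label{add}
\Big\|N_R-\sum_QN(f-u,Q)\Big\|_2\le\frac{CR^d}L,\qquad |L^{-d}\E N_L-\mu(u)|\le\frac CL .
\end{equation}
The constants do not depend on $u$.
\end{proposition}

\begin{proof}
By \eqref{mean} and \eqref{der}, $\E N_R=\int_u^\infty\sum_S\int_Sp^{\La_R}(x,-w,1)\,dx\,dw$. The formula for $\mu$ follows from \eqref{stab} and stationarity. Positivity is the barrier argument of \cite{NS}. With positive probability, the interior of a given unit cube contains a union of components of $\{f\ge u\}$ diffeomorphic to $\mathbb S^k\times\mathbb D^{d-k}$, and each such cube contributes at least $1$ to the count.

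Almost surely, the critical points of $f$ on the faces of a box are non-degenerate and have distinct values. By Lemma \ref{lm:jump}, the count is at most $C_d$ times their number. For a smooth Gaussian field with non-degenerate jets, the number of critical points in a compact set has moments of all orders \cite{GS}. Summing over unit cells gives the $L^p$ bound, for boxes of any dimension with sides at least $1$.

When a box is cut in two by a hyperplane, its count differs from the sum of the two new counts by at most the total Betti number of $X(f-u)$ in the cut. This is clear for components and follows from \eqref{MV} below for Betti numbers. The cuts that produce the cubes $Q$ have total area at most $dR^d/L$, which proves the first bound in \eqref{add}. The second follows on letting $R\to\infty$. It only uses first moments on the cuts, that is, \eqref{mean} in dimension $d-1$.
\end{proof}

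\section{Gaussian fluctuations}

Put $V_R=R^d\int_{\La_{4R}}|K|$. The following results hold for each count and every $u\in\R$, under Assumption \ref{ass}.

\begin{theorem}\label{thm:long}
If $K\notin L^1(\R^d)$, then
\[
\Var\Big(N_R-\rho(u)\int_{\La_R}f\Big)=o(V_R).
\]
In particular, under \eqref{rv},
\[
\frac{\Var N_R}{R^{2d-\beta}\mathcal L(R)}\longrightarrow\rho(u)^2\int_{\La_1\times\La_1}\frac{dx\,dy}{|x-y|^\beta},
\]
and if $\rho(u)\ne0$, then $(N_R-\E N_R)/\sqrt{\Var N_R}$ converges in law to $\mathcal N(0,1)$.
\end{theorem}

\begin{remark}
Since $\int_u^\infty\rho>0$, each half-line $(u,\infty)$ contains a set of positive measure on which $\rho>0$. For numbers of components, $\rho(u)>0$ for all large $u$. Indeed, a local maximum has jump $1$, and the conditional Hessian is a fixed Gaussian matrix minus $u$ times a positive definite one.
\end{remark}

\begin{theorem}\label{thm:lower}
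If the spectral measure dominates a positive multiple of Lebesgue measure on some non-empty open set, then $\liminf_{R\to\infty} R^{-d}\Var N_R>0$.
\end{theorem}

A non-zero integrable covariance has a continuous spectral density, so Theorem \ref{thm:lower} applies to it. This gives the positivity in the next statement. For component counts, the convergence of the variance is proved in \cite{Cov}, and the normal limit overlaps with \cite{CLT,HL,McA}.

\begin{theorem}\label{thm:short}
If $K\in L^1(\R^d)$, then $R^{-d}\Var N_R\to\sigma^2$ for some $\sigma^2\in(0,\infty)$, and $R^{-d/2}(N_R-\E N_R)$ converges in law to $\mathcal N(0,\sigma^2)$.
\end{theorem}

The proofs are in Sections \ref{pf:gauss} and \ref{pf:lower}.

\section{Terms of higher order}

\begin{assumption}\label{ass2}
For some $\beta\in(0,2)$ and $\kappa>0$, we have $K(x)\sim\kappa|x|^{-\beta}$, and $|\partial^\alpha K(x)|\le C_\alpha|x|^{-\beta-|\alpha|}$ for all $\alpha$. The spectral measure dominates $c|\xi|^{\beta-d}d\xi$ near the origin, for some $c>0$.
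\end{assumption}

This holds for the Cauchy covariance with $\beta<2$; the spectral bound is seen by writing it as a mixture of Gaussian kernels. Let $m$ be the largest integer with $m\beta<2$, and let $\wick{f^q}$ be the Wick power of $f$.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass2}, $\mu\in C^m(\R)$, and for all $u\in\R$ and $\eps>0$,
\[
\Big\|N_R-\E N_R-\sum_{q=1}^m\frac{(-1)^q\mu^{(q)}(u)}{q!}\int_{\La_R}\wick{f^q}\Big\|_2=O(R^{d-1+\eps}).
\]
\end{theorem}

The smoothness of $\mu$ is proved below and the expansion in Section \ref{pf:main}.

For $q\beta<d$, Dobrushin and Major \cite{DM} proved that the normalised sum $R^{q\beta/2-d}\sum_{z\in\La_R\cap\mathbb Z^d}\wick{f(z)^q}$ converges in law to a non-zero element $\mathsf H_q$ of the $q$-th Wiener chaos. It is not Gaussian if $q\ge2$, and $\mathsf H_2$ has a Rosenblatt law. The sum can be replaced by the integral, because their variances and their covariance are all asymptotic to the same multiple of $R^{2d-q\beta}$. With Theorem \ref{thm:lower}, this gives the following.

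\begin{corollary}\label{cor:herm}
Suppose that Assumption \ref{ass2} holds. If $q$ is the first index in $\{1,\dots,m\}$ with $\mu^{(q)}(u)\ne0$, then $\Var N_R\sim CR^{2d-q\beta}$ with $C>0$, and
\[
R^{q\beta/2-d}(N_R-\E N_R)\longrightarrow\frac{(-1)^q\mu^{(q)}(u)}{q!}\,\mathsf H_q\quad\text{in law}.
\]
If there is no such index, then $cR^d\le\Var N_R\le R^{2d-2+o(1)}$ for large $R$. For $d=2$ this reads $\Var N_R=R^{2+o(1)}$.
\end{corollary}

For level sets $\mu$ is even, so the first term always vanishes at $u=0$.

\subsection{Smoothness in the level}\label{sec:smooth}

\begin{lemma}\label{lm:calc}
Let $I$ be a compact interval and $\chi>0$. Suppose that, for large $L$, functions $\Phi_L\in C^\infty(I)$ satisfy $\|\Phi_L-\mu\|_\infty\le C_0/L$ and $\|\Phi_L\|_{C^n}\le C_nL^{1+n\chi}$ for all $n\ge1$. If $q\chi<1$, then $\mu\in C^q(I)$ and $\|\Phi_L-\mu\|_{C^q}\le CL^{q\chi-1+\eps}$, where $C$ depends only on $\eps,q,\chi,I$ and the $C_n$.
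\end{lemma}

\begin{proof}
Interpolation between $C^0$ and $C^n$ gives $\|\Phi_{2L}-\Phi_L\|_{C^q}\le CL^{q\chi-1+2q/n}$. Take $n$ large and sum over the scales $2^iL$.
\end{proof}

Let $H$ be the Cameron--Martin space of $f$. Fix a small $\delta>0$ and put $\ell=L^{1+\delta}$. Given $n_0$, choose a real Schwartz function $\zeta$ with compactly supported Fourier transform and $\zeta(x)=1+O(|x|^{n_0})$. If $\widehat v$ is supported near $0$, then $\|v\|_H^2\le C\int|\widehat v|^2|\xi|^{d-\beta}d\xi$. By scaling, for large $\ell$,
\begin{equation}\label{CM}
\|x^\alpha\zeta(x/\ell)\|_H\le C\ell^{|\alpha|+\beta/2}.
\end{equation}

Take $n_0\ge1/\delta$, put $\zeta_L=\zeta(\cdot/\ell)$, and let $\Psi_L(u)=L^{-d}\E N(f-u\zeta_L,\La_L)$. On $\La_L$ we have $|\zeta_L-1|\le C/L$. So \eqref{lip} and \eqref{add} give $|\Psi_L-\mu|\le C/L$ on compact intervals, while \eqref{mean} gives $\Psi_L(u)\le C(1+|u|)^d$ on $\R$.

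By \eqref{CM}, $f$ has the law of $f'+\lambda Z\zeta_L$, where $\lambda=c\ell^{-\beta/2}$ and $Z$ is a standard normal variable independent of $f'$. Thus $\Psi_L$ is an average over the level, the test function being the centred normal density $h_\lambda$ of variance $\lambda^2$:
\[
\Psi_L(u)=L^{-d}\int_\R h_\lambda(u-w)\,\E N(f'-w\zeta_L,\La_L)\,dw .
\]
Since $N\ge0$ and $|h_\lambda^{(n)}|\le C_n\lambda^{-n}h_\lambda*h_\lambda$, we get, on compact intervals,
\[
|\Psi_L^{(n)}|\le C_n\lambda^{-n}\,h_\lambda*\Psi_L\le C_n'\ell^{n\beta/2}.
\]
Lemma \ref{lm:calc}, with $\chi=(1+\delta)\beta/2<1/m$, shows that $\mu\in C^m(\R)$.

\begin{example}\label{ex}
For every $d\ge2$ and $\beta\in(0,1)$, there is an isotropic field satisfying Assumption \ref{ass2} whose number of nodal components has a Rosenblatt limit.

Let $g_0$ and $g_1$ be independent, with covariances $e^{-|x|^2/2}$ and $(1+|x|^2)^{-\beta/2}$. For $a>0$ and $M\ge1$, put $f_M=g_0+a\,g_1(\cdot/M)$. Let $\mu_M$ and $\mu_*$ be the densities of level set components of $f_M$ and $g_0$. By Corollary \ref{cor:herm}, it suffices to arrange that $\mu_M''(0)\ne0$.

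Fix $a$. Applied to $g_0$ conditionally on $g_1$, the bounds \eqref{lip} and \eqref{mean} are uniform in $M$. So is the second bound in \eqref{add}. The norm of $\zeta(\cdot/M\ell)$ in the Cameron--Martin space of $f_M$ is at most $C\ell^{\beta/2}$, by \eqref{CM} for $g_1$. With this function as $\zeta_L$, all the constants in the argument above are independent of $M$. Lemma \ref{lm:calc} then approximates $\mu_M$ in $C^2([-1,1])$, uniformly in $M$, by functions whose $C^3$ norms are bounded in $M$. Hence $(\mu_M)$ is relatively compact in $C^2([-1,1])$.

On a fixed cube $\La_L$, \eqref{lip} allows us to replace $g_1(\cdot/M)$ by $g_1(0)$ as $M\to\infty$. Together with \eqref{add}, this gives $\mu_M\to\mu_**h_a$ pointwise. Therefore $\mu_M''(0)\to\int\mu_*h_a''$. The function $\mu_*$ is positive, even and integrable, and $a^3h_a''\to-(2\pi)^{-1/2}$ boundedly as $a\to\infty$. So $\mu_M''(0)<0$ if $a$ and then $M$ are large.
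\end{example}

\appendix
\section*{Appendix}
\setcounter{section}{1}\setcounter{equation}{0}\setcounter{theorem}{0}

\subsection{Proofs of Lemma \ref{lm:jump} and Theorem \ref{thm:prim}}\label{pf:prim}

For compact polyhedra $Y,Y'$ meeting in a subpolyhedron $\Sigma$, the Mayer--Vietoris sequence gives
\begin{equation}\label{MV}
b_k(Y\cup Y')=b_k(Y)+b_k(Y')-b_k(\Sigma)+n_k+n_{k-1},
\end{equation}
where $n_k\le b_k(\Sigma)$ is the dimension of the kernel of $H_k(\Sigma)\to H_k(Y)\oplus H_k(Y')$. The use of these kernels to prove stabilisation is borrowed from \cite{YSA}.

\begin{proof}[Proof of Lemma \ref{lm:jump}]
Let $(\varphi,x)$ be simple. Near $x$, write $B=\{(y,z):z_i\ge0\}$ and $\varphi=\varphi(y,0)+\sum z_i\varphi_i(y,z)$, with $\varphi_i\ne0$. Apply the Morse lemma to $\varphi(y,0)$ and replace $z_i$ by $z_i|\varphi_i|$. This gives coordinates in which $\varphi=\sum\pm y_i^2+\sum\pm z_i$. Let $U$ be the trace on $B$ of a small closed ball in these coordinates. Let $\eta\ge0$ be a bump function supported inside that ball and equal to $1$ near $x$.

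For small $\eps$, the functions $\varphi+s\eta$ with $0<|s|\le\eps$ are regular, so $N^\pm=N(\varphi\pm\eps\eta,B)$. Write $X(\varphi\pm\eps\eta)\cap B=Y^\pm\cup Y'_B$, where $Y^\pm$ is the part in $U$ and $Y'_B$ is the part outside the relative interior of $U$. The sets $Y_B'$ and $\Sigma=Y^\pm\cap Y_B'$ do not depend on the sign. Up to homeomorphism, $Y^\pm$ and $\Sigma$ belong to a finite list depending on $d$. The bound on $J_B$ follows from \eqref{MV} for Betti numbers. For components, only those meeting $U$ can change.

In the second statement, $U$, $\eta$ and $\eps$ can be chosen independently of the large box $B$. The bounded integers $n_k$ are non-decreasing in $B$, and hence eventually constant. For components, finitely many of those of $X(\varphi\pm\eps\eta)$ meet $U$, and the bounded ones among them eventually lie inside $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prim}]
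Put $\varphi_\tau=\varphi+\tau v$, and consider
\[
\Theta_S:S\times\R\times S^\perp\to\R^{1+d},\qquad\Theta_S(x,\tau,w)=\theta(x,\varphi_\tau,w).
\]
Differentiating $a=\varphi_\tau(x)-b\cdot x$ gives $da+x\cdot db=v(x)\,d\tau$. So the Jacobian of $\Theta_S$ is $|v(x)\det D_S^2\varphi_\tau(x)|$.

We discard three null sets of parameters $\theta$. The first consists of the critical values of the maps $\Theta_S$. The second is the union of the images of the hypersurfaces $\{\tau=0\}$, $\{\tau=1\}$ and $\{w_i=\partial_i\varphi_\tau(x)\}$. The third consists of the regular values that have two preimages with the same $\tau$ and different $x$. This last set is null because countably many local inverses suffice, and on each of them $\nabla_\theta\tau=(1,x)/v(x)$. These gradients are different for different $x$.

For any remaining $\theta$, consider the pairs $(x,\tau)\in B\times[0,1]$ such that $x$ is a critical zero of $\varphi_\tau-A_\theta$. They form a compact set and are isolated within each face. They cannot accumulate on a smaller face, since a normal derivative would vanish there. So they are finite in number, and each gives a simple pair. At each of them the critical value crosses $0$ with speed $v(x)\ne0$. Therefore
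\[
N(\varphi+v-A_\theta,B)-N(\varphi-A_\theta,B)=\sum_{(x,\tau)}\operatorname{sign}(v(x))\,J_B(\varphi_\tau-A_\theta,x).
\]
Multiply by $h(\theta)$ and apply the area formula, with and without absolute values. The primitive is finite by the resulting bound, applied to a large negative constant $v$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:long} and \ref{thm:short}}\label{pf:gauss}

We use standard Malliavin calculus \cite{NP}, with derivative $D$, and write $K_x=K(\cdot-x)\in H$. For $0<s<1$, put $t=\sqrt{1-s^2}$, and let $T_s$ be the operator that multiplies the $n$-th chaos by $s^n$. If $G\in L^2$ has chaos components $G_n$, then
\[
e_G(s):=\E\|s^{-1}DT_sG\|_H^2=\sum_{n\ge1}ns^{2n-2}\E G_n^2.
\]
Consequently
\begin{equation}\label{OU}
\Var G=\int_0^12s\,e_G(s)\,ds,\qquad\Var(G-T_rG)\le\int_r^12s\,e_G(s)\,ds.
\end{equation}
By Mehler's formula, $T_sN_R=\E[N(sf-u+tg,\La_R)\mid f]$. Its derivatives in the directions of $H$ are given by \eqref{der}, whence
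\[
Z_R(s):=s^{-1}DT_sN_R=\sum_S\int_Sp^{\La_R}(x,sf-u,t)\,K_x\,dx .
\]
Let $\pi_s(x)=p^\infty(x,sf-u,t)$. This is a stationary, square-integrable functional of $f$.

\begin{lemma}\label{lm:Z}
For $R\ge1$ we have $\E\|Z_R(s)\|_H^2\le CV_R\,t^{-1}\log(2/t)$. For fixed $s$,
\[
\E\Big\|Z_R(s)-\int_{\La_R}\pi_s(x)K_x\,dx\Big\|_H^2=o(V_R).
\]
\end{lemma}

Since $s\,ds=-t\,dt$, the first bound is integrable in \eqref{OU}.

\begin{proof}
Write $\omega_x=\omega(x,sf-u,t)$. For $x,y$ in the same face and $r=|x-y|$, we claim that
\begin{equation}\label{two}
\E\omega_x\omega_y\le C\quad(r\ge1),\qquad\E\omega_x\omega_y\le Ct^{-1}(t+r)^{-j}\quad(r\le1).
\end{equation}
This is clear for $s\le1/2$, so let $s>1/2$. Let $(Y,\Xi)$ be a centred Gaussian vector with bounded variances and with $Y$ uniformly non-degenerate. The conditional moments of $\Xi$ grow polynomially in $Y$, so
\[
\E[\Gamma(Y)(1+|\Xi|)^{2d}]\le C\int\Gamma\qquad\text{for all }\Gamma\ge0.
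\]
We take for $\Xi$ the Hessians of $f$ at $x$ and $y$.

If $r\ge1$, take $Y=(f(x),\nabla_Sf(x),f(y),\nabla_Sf(y))$. It is uniformly non-degenerate by compactness and the decay of $K$ and its derivatives. This gives the first bound. If $0<r\le1$, drop $f(y)$ from the exponential and take
\[
Y=\big(f(x),\ \nabla_Sf(x),\ (\nabla_Sf(y)-\nabla_Sf(x))/r\big).
\]
This vector stays non-degenerate as $r\to0$, because the $2$-jet of $f$ is non-degenerate. We obtain $Ct^{-1}r^{-j}$. Dropping the whole exponential at $y$ gives instead $Ct^{-j-1}$. This proves \eqref{two}.

Since $\langle K_x,K_y\rangle_H=K(x-y)$, the term of $Z_R(s)$ coming from $S$ has second moment at most
\[
CR^jt^{-1}\log(2/t)+C\int_{S\times S}|K(x-y)|\,dx\,dy .
\]
For $j=d$ the integral is at most $V_R$. For the other faces, recall that all derivatives of $K$ are bounded. On a unit cube $Q$, interpolation gives $\sup_Q|K|\le C(\int_Q|K|)^{1-1/(2d)}$. By H\"older's inequality, these suprema have sum at most $CR^{1/2}\int_{\La_{4R}}|K|$ over the lattice cubes meeting $\La_{2R}$. So the integral is $O(R^{-1/2}V_R)$ when $j<d$. This proves the first statement, and shows that the boundary faces are negligible for fixed $s$.

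For interior $x$, put $\Delta_x=p^{\La_R}(x,sf-u,t)-\pi_s(x)$. Then $\E\Delta_x^2$ is bounded. By \eqref{stab}, stationarity and dominated convergence, it tends to $0$ as $\operatorname{dist}(x,\La_R^c)\to\infty$. Hence
\[
\E\Big\|\int_{\La_R}\Delta_xK_x\,dx\Big\|_H^2\le\int_{\La_{4R}}|K|\ \int_{\La_R}\E\Delta_x^2\,dx=o(V_R).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:long}]
The field $sf+tg$ has the law of $f$, so Bayes' formula gives $\E\pi_s(0)=\rho(u)$. For $G=N_R-\rho(u)\int_{\La_R}f$, Lemma \ref{lm:Z} therefore yields
\[
e_G(s)=\int_{\La_R\times\La_R}K(x-y)\Cov(\pi_s(x),\pi_s(y))\,dx\,dy+o(V_R).
\]
By mixing, the covariance tends to $0$ as $|x-y|\to\infty$. Since $V_R/R^d\to\infty$, we get $e_G(s)=o(V_R)$. Dominated convergence in \eqref{OU} gives $\Var G=o(V_R)$.

Under \eqref{rv}, Karamata's theorem gives $V_R=O(R^{2d-\beta}\mathcal L(R))$. The Gaussian variable $\int_{\La_R}f$ has variance asymptotic to $R^{2d-\beta}\mathcal L(R)\int_{\La_1\times\La_1}|x-y|^{-\beta}dx\,dy$. The other assertions follow.
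\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:short}]
Now $V_R=O(R^d)$. Fix $r<1$ and put $G_R=R^{-d/2}(T_rN_R-\E N_R)$. Gaussian integration by parts \cite[Theorem 2.9.1]{NP} gives
\[
\frac d{d\lambda}\E e^{i\lambda G_R}=-\lambda\,\E[\Gamma_Re^{i\lambda G_R}],\qquad\Gamma_R=\frac r{R^d}\int_0^r\langle Z_R(r),Z_R(s)\rangle_H\,ds,
\]
and $\E\Gamma_R=\Var G_R$. By Lemma \ref{lm:Z}, up to an error tending to $0$ in $L^1$,
\[
R^{-d}\langle Z_R(r),Z_R(s)\rangle_H=\int_{\R^d}K(z)\,R^{-d}\int_{\La_R\cap(\La_R-z)}\pi_r(x)\pi_s(x+z)\,dx\,dz .
\]
For each $z$, the inner average converges in $L^1$ to a constant, by the ergodic theorem. By dominated convergence in $z$ and then in $s$, $\Gamma_R$ converges in $L^1$ to a constant $\sigma_r^2$. The differential equation shows that $G_R$ converges in law to $\mathcal N(0,\sigma_r^2)$.

By \eqref{OU} and Lemma \ref{lm:Z}, $\sup_{R\ge1}R^{-d}\Var(N_R-T_rN_R)\to0$ as $r\to1$. Both limits in the theorem follow, with $\sigma=\lim_{r\to1}\sigma_r$. Theorem \ref{thm:lower} gives $\sigma>0$.
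\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}\label{pf:lower}

Cameron--Martin shifts were used for lower bounds in \cite{Fl}. There they imitate a change of level, whereas ours is a wave packet that turns the excursion set into stripes.

Let $O$ be the open set of the statement, which we may take bounded and symmetric. Choose $\xi\in O$ with no zero coordinate, and put $\psi(y)=\cos(\xi\cdot y)$ and $F=f-u$. We will construct a real Schwartz function $v$, with $\widehat v$ supported in $O$, such that for large $R$,
\begin{equation}\label{drop}
\E N(F+v(\cdot-x),\La_R)-\E N_R\le-1\quad\text{for all }x\in\La_{R/2}.
\end{equation}

This suffices. Indeed, $f$ has an independent summand with spectral density $c\mathbf 1_O$. Let $M_x$ be the Cameron--Martin density of the shift of that summand by $v(\cdot-x)$. The left side of \eqref{drop} is $\Cov(N_R,M_x)$. Moreover
\[
\Cov(M_0,M_x)=\exp\big(c'\langle v,v(\cdot-x)\rangle_{L^2}\big)-1
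\]
is integrable in $x$. The Cauchy--Schwarz inequality for $N_R$ and $\int_{\La_{R/2}}M_x\,dx$ then gives $(R/2)^{2d}\le CR^d\Var N_R$.

\emph{Step 1.} Let $Q=\La_r$, where $r$ is large and $\psi$ does not vanish at the vertices of $Q$. Then $\psi$ is regular on $Q$, and $X(\psi)\cap Q$ is a disjoint union of $O(r)$ convex sets. Thus $N(F+a\psi,Q)\to N(\psi,Q)\le Cr$ a.s.\ as $a\to\infty$. By \eqref{lip} and Fatou's lemma,
\[
\E N(F+a_0\psi,Q)\le Cr+C\int_{a_0}^\infty\sum_S\int_S|\psi(y)|\,\omega(y,a\psi-u,1)\,dy\,da .
\]
Each vertex contributes $O(1)$. On the other faces $\psi^2+|\nabla_S\psi|^2\ge c$, so $\omega\le C(1+a)^de^{-ca^2}$. We can therefore fix $a_0$ so that $\E N(F+a_0\psi,Q)\le\frac14\mu(u)r^d$ for all large such $r$. From here on, constants may depend on $a_0$.

\emph{Step 2.} Let $v_0$ be $a_0\psi$ times a cut-off function of bounded $C^2$ norm, equal to $1$ on $\La_{r-2}$ and supported inside $Q$. By \eqref{lip}, replacing $a_0\psi$ by $v_0$ changes the mean count in $Q$ by $O(r^{d-1})$. Let $B$ be any box containing $Q$ in its interior. The fields $F$ and $F+v_0$ agree on $\partial Q$ and outside $Q$. By \eqref{MV}, or directly for components,
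\[
N(F+v_0,B)-N(F,B)\le N(F+v_0,Q)-N(F,Q)+2\sum_kb_k(X(F)\cap\partial Q).
\]
The last sum has mean $O(r^{d-1})$, by Mayer--Vietoris and \eqref{mean} on the closed faces of $\partial Q$. So for large $r$ the left side has mean at most $-\frac12\mu(u)r^d$, uniformly in $B$.

\emph{Step 3.} Let $\eta$ be the convolution of $\mathbf 1_{\La_1}$ with a Schwartz probability density whose Fourier transform has compact support, chosen so that $\|\eta-\mathbf 1_{\La_1}\|_{L^1}\le\eps$. Put $v=a_0\psi\,\eta(\cdot/r)$. For large $r$, $\widehat v$ is supported in $O$, and $\|v\|_{C^2}$ is bounded independently of $\eps$. By \eqref{lip}, replacing $v_0$ by $v$ changes the mean count in $B=\La_R-x$ by at most $C(\eps r^d+r^{d-1})$, plus boundary terms. These tend to $0$ as $R\to\infty$, uniformly over $x\in\La_{R/2}$. Choosing $\eps$ small and then $r$ large proves \eqref{drop}, by stationarity.\qed

\subsection{Proof of Theorem \ref{thm:main}}\label{pf:main}

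Put $a_q=(-1)^q\mu^{(q)}(u)/q!$ and
\[
G_R=N_R-\sum_{q=1}^ma_q\int_{\La_R}\wick{f^q},\qquad\nu(R)=1+R^{1-d}\sqrt{\Var G_R}.
\]
We show that $\nu(R)=R^{o(1)}$ by comparing two scales $L$ and $R=nL$, where $L$ is large and $n$ is an integer. Keep the notation $\delta$ and $\ell=L^{1+\delta}$ of Section \ref{sec:smooth}. Constants may depend on $\delta$ and $u$.

\emph{Step 1: adding a small noise.} An analytic field is determined by its restriction to any cube, so distant cubes are not nearly independent. To remedy this, let $W$ be an independent white noise and put $Y=f+\eps_LW$. Let $\tilde f$ be the convolution of $Y$ with a smooth mollifier of radius $\vartheta_L\le1$. Choose $\vartheta_L$, and then $\eps_L$, as negative powers of $L$ such that
\[
\E\|\tilde f-f\|_{C^1(\La_L)}\le L^{-2d-8}.
\]
Define $\tilde N(w)=\min(N(\tilde f-w,\La_L),L^{d+1})$. We claim that, uniformly in $w$,
\begin{equation}\label{noise}
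\|\tilde N(w)-N(f-w,\La_L)\|_2\le CL^{d-1}.
\end{equation}
The truncation costs $O(L^{d-1})$, by the bound on the fourth moment. It remains to show that the two counts agree outside an event of probability $O(L^{-4})$.

We use the quantitative Bulinskaya argument of \cite{NS}. Put $\tau=L^{-2d-4}$. Suppose that $\|f\|_{C^2(\La_L)}\le L$, and that $|f-w|+|\nabla_Sf|\le\tau$ at some point of a face $S$. Then this quantity is at most $C\tau$ on a subset of $S$ of measure at least $c(\tau/L)^j$. The mean measure of the set where it is at most $C\tau$ is $O(L^j\tau^{j+1})$. So the event has probability $O(L^{2d}\tau)=O(L^{-4})$. The events $\|f\|_{C^2(\La_L)}>L$ and $\|\tilde f-f\|_{C^1(\La_L)}>c\tau$ also have probability $O(L^{-4})$. Outside these three events, the segment from $f-w$ to $\tilde f-w$ consists of regular functions. This proves \eqref{noise}.

The variable $\tilde N(w)$ is a function of the restriction of $Y$ to $Q^+=\La_{L+2}$. The Cameron--Martin space $\mathcal H$ of this restriction is $L^2(Q^+)$, with a norm that satisfies
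\[
\|v\|_{\mathcal H}\le\|v_1\|_H+\eps_L^{-1}\|v-v_1\|_{L^2(Q^+)}\qquad\text{for all }v_1\in H .
\]
Take $v_1=x^\alpha\zeta(x/\ell)$, with $n_0$ so large that $\eps_L^{-1}L^{d/2-\delta n_0}\le1$. Then \eqref{CM} gives
\begin{equation}\label{mono}
\|x^\alpha\|_{\mathcal H}\le C_\alpha\ell^{|\alpha|+\beta/2}.
\end{equation}

\emph{Step 2: cancelling the dependence on the level.} Put $\Phi_L(w)=L^{-d}\E\tilde N(w)$. Adding a constant to $Y$ on $Q^+$ adds the same constant to $\tilde f$ on $\La_L$. The Cameron--Martin formula and \eqref{mono} therefore give $|\Phi_L^{(i)}|\le C_iL\ell^{i\beta/2}$ for all $i$. Also $|\Phi_L-\mu|\le C/L$, by \eqref{add} and \eqref{noise}. By Lemma \ref{lm:calc}, the numbers $\tilde a_q=(-1)^q\Phi_L^{(q)}(u)/q!$ satisfy
\begin{equation}\label{coef}
|\tilde a_q-a_q|\le CL^{q\beta/2-1+2\delta},\qquad1\le q\le m.
\end{equation}
Define
\[
U=\tilde N(u)-\sum_{q=1}^m\tilde a_q\int_{\La_L}\wick{\tilde f^{\,q}},
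\]
and let $U_q\in\mathcal H^{\otimes q}$ be its chaos kernels. After adding a constant $\tau$ to $Y$, the mean of $U$ is $L^d(\Phi_L(u-\tau)-\sum_q\tilde a_q\tau^q)$. It is also $\sum_{q\ge0}\tau^q\langle U_q,1^{\otimes q}\rangle$. Hence
\begin{equation}\label{match}
\langle U_q,1^{\otimes q}\rangle=0,\qquad1\le q\le m .
\end{equation}

\emph{Step 3: decorrelation.} Let $U^z$ be the same functional of $Y(z+\cdot)$. We claim that
\begin{equation}\label{decor}
|\Cov(U,U^z)|\le C\min(1,\ell^2/|z|^2)\Var U .
\end{equation}
We may assume that $\eta=\ell/|z|<1$. Then $Q^+$ and $z+Q^+$ are disjoint, and the cross-covariance of the two restrictions of $Y$ is $k(x,y)=K(z+y-x)$. View $k\in\mathcal H\otimes\mathcal H$ as an operator on $\mathcal H$. It is the correlation operator of two isonormal processes, so its operator norm is at most $1$, and
\begin{equation}\label{chaos}
\Cov(U,U^z)=\sum_{q\ge1}q!\,\langle U_q,k^{\otimes q}U_q\rangle .
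\end{equation}

Expand $K$ around $z$ to order $n_1-1$. By Assumption \ref{ass2} and \eqref{mono}, the term in $x^\alpha y^{\alpha'}$ has norm $O(\eta^{\beta+|\alpha|+|\alpha'|})$ in $\mathcal H\otimes\mathcal H$. The remainder has norm at most
\[
C\eps_L^{-2}L^d(L/|z|)^{n_1}=C\eps_L^{-2}L^{d-\delta n_1}\eta^{n_1},
\]
which is $O(\eta^2)$ if $n_1$ is large. Thus $\|k\|\le C\eta^\beta$. With $v(x)=\nabla K(z)\cdot x$, we can write
\[
k=K(z)\,1\otimes1+1\otimes v-v\otimes1+k',
\]
where the four terms have norms $O(1)$, $O(\eta)$, $O(\eta)$ and $O(\eta^2)$.

In \eqref{chaos}, the indices $q>m$ contribute at most $C\eta^{(m+1)\beta}\Var U$, and $(m+1)\beta\ge2$. For $q\le m$, expand $k^{\otimes q}$ using the four terms. A product built only from the first and second, or only from the first and third, has $1^{\otimes q}$ on one side. It contributes nothing, by \eqref{match}. Every other product contains $k'$ or both middle terms, and so has norm $O(\eta^2)$. This proves \eqref{decor}.

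\emph{Step 4: iteration.} Let $z$ range over the centres of the $n^d$ cubes of side $L$ that tile $\La_R$. We compare $G_R$ with $\sum_zU^z$. By \eqref{add} and \eqref{noise}, the counts differ by $O(R^d/L)$ in $L^2$. So do the integrals of $\wick{f^q}$ and $\wick{\tilde f^{\,q}}$, because $\|\tilde f(0)-f(0)\|_2\le C/L$. Finally we use \eqref{coef} and $\|\int_{\La_R}\wick{f^q}\|_2\le CR^{d-q\beta/2}$. This gives
\[
\Big\|G_R-\sum_zU^z\Big\|_2\le CR^dL^{2\delta-1}.
\]
The case $n=1$ yields $\sqrt{\Var U}\le CL^{d-1+2\delta}\nu(L)$. By \eqref{decor},
\[
\Var\Big(\sum_zU^z\Big)\le CL^{2\delta}n^{2d-2}\log(2n)\Var U .
\]
Combining these bounds,
\[
\nu(R)\le CR^{4\delta}\big(n+\nu(R/n)\big).
\]

Let $\varkappa=\limsup_{R\to\infty}\log\nu(R)/\log R$. Since $\|G_R\|_2\le CR^d$, we have $0\le\varkappa\le1$. Fix $\eps\in(0,1)$ and take $n=\lceil R^\eps\rceil$. Then $\varkappa\le4\delta+\max(\eps,(1-\eps)\varkappa)$. Letting $\delta\to0$ gives $\varkappa\le\eps$. Hence $\varkappa=0$, which proves the theorem.\qed

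\begin{thebibliography}{99}
\bibitem{AW} J.-M. Aza\"is and M. Wschebor. \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.
\bibitem{Fl} D. Beliaev, M. McAuley and S. Muirhead. Fluctuations of the number of excursion sets of planar Gaussian fields. \emph{Probab. Math. Phys.}, 3, 2022.
\bibitem{CLT} D. Beliaev, M. McAuley and S. Muirhead. A central limit theorem for the number of excursion set components of Gaussian fields. \emph{Ann. Probab.}, 52, 2024.
\bibitem{Cov} D. Beliaev, M. McAuley and S. Muirhead. A covariance formula for the number of excursion set components of Gaussian fields and applications. arXiv:2303.07823.
\bibitem{BM} P. Breuer and P. Major. Central limit theorems for non-linear functionals of Gaussian fields. \emph{J. Multivariate Anal.}, 13, 1983.
\bibitem{DM} R. L. Dobrushin and P. Major. Non-central limit theorems for non-linear functionals of Gaussian fields. \emph{Z. Wahrsch. Verw. Gebiete}, 50, 1979.
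\bibitem{GS} L. Gass and M. Stecconi. The number of critical points of a Gaussian field: finiteness of moments. \emph{Probab. Theory Related Fields}, 190, 2024.
\bibitem{GM} M. Goresky and R. MacPherson. \emph{Stratified Morse Theory}. Springer, 1988.
\bibitem{HL} C. Hirsch and R. Lachi\`eze-Rey. Functional central limit theorem for topological functionals of Gaussian critical points. Preprint, 2024.
\bibitem{L} R. Lachi\`eze-Rey. Two-dimensional Kac-Rice formula. Application to shot noise processes excursions. arXiv preprint, 2016.
\bibitem{McA} M. McAuley. Limit theorems for non-local functionals of smooth Gaussian fields via quasi-association. arXiv:2601.04002.
\bibitem{MM} M. McAuley and S. Muirhead. Limit theorems for the number of sign and level-set clusters of the Gaussian free field. arXiv:2501.14707.
\bibitem{NS} F. Nazarov and M. Sodin. Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions. \emph{J. Math. Phys. Anal. Geom.}, 12, 2016.
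\bibitem{NP} I. Nourdin and G. Peccati. \emph{Normal Approximations with Malliavin Calculus}. Cambridge University Press, 2012.
\bibitem{T} M. S. Taqqu. Convergence of integrated processes of arbitrary Hermite rank. \emph{Z. Wahrsch. Verw. Gebiete}, 50, 1979.
\bibitem{YSA} D. Yogeshwaran, E. Subag and R. J. Adler. Random geometric complexes in the thermodynamic regime. \emph{Probab. Theory Related Fields}, 167, 2017.
\end{thebibliography}
\end{document}
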